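\documentclass[11pt]{amsart}

\usepackage{amsmath,amssymb}
\usepackage{a4wide}

\newcommand{\R}{{\mathbb R}}
\newcommand{\Per}{\mathrm{Per}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\diam}{\mathrm{diam}}
\newcommand{\len}{\mathrm{len}}
\newcommand{\dev}{\mathrm{dev}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\eps}{\varepsilon}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{The honeycomb theorem for fractional perimeters of order close to one}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that there is $s_0<1$ such that, for every $s\in(s_0,1)$, the regular hexagonal tiling has the least fractional $s$-perimeter per unit area among all partitions of the plane into measurable cells of area at most one. Among periodic partitions it is the only minimizer, whatever the period and the number of cells. We also find the first two terms of the minimal energy of a planar cluster with a large number of cells of unit area.
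\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

By a partition of the plane we mean a finite or countable family $\E=(E_i)$ of measurable sets of positive measure, called cells, which are disjoint and cover $\R^2$ up to null sets. Let $s\in(0,1)$. The fractional perimeter of a set $E$ \cite{crs} and the energy of $\E$ in an open set $\Omega$ \cite{cm,cn} are
\[
\Per_s(E):=\int_E\int_{\R^2\setminus E}\frac{dx\,dy}{|x-y|^{2+s}},\qquad
\mathcal P_s(\E;\Omega):=\sum_i\iint_{(E_i\times E_i^c)\setminus(\Omega^c\times\Omega^c)}\frac{dx\,dy}{|x-y|^{2+s}}.
\]
The honeycomb problem asks which partition into cells of unit area has the least energy per unit area. For the classical perimeter, which corresponds to the limit $s\to1$, the answer is the honeycomb, that is, the edge-to-edge tiling by copies of the regular hexagon $H$ of unit area. This is due to Fejes T\'oth \cite{ft} for convex cells and to Hales \cite{hales} in general.

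For the fractional perimeter, existence and partial regularity of minimizers were obtained in \cite{cm} for finite clusters and in \cite{cn2} for periodic partitions. In \cite{cfn} Cesaroni, Fragal\`a and Novaga proved that there is an optimal tiling by the lattice translates of a single cell, and conjectured that it is the honeycomb. By Steiner symmetrization they confirmed this among convex cells \cite{cfn,cfn2}. To our knowledge, without convexity the problem was open for every value of $s$, even with one cell per period.

In this paper we solve it for $s$ close to $1$, with no assumption on the shape of the cells. In Theorem \ref{main} we find $s_0<1$ such that, if $s\in(s_0,1)$ and the translates of the sets $E_1,\dots,E_N$ of area at most $1$ under a lattice tile the plane, then
\[
\sum_{i=1}^N\Per_s(E_i)\ \ge\ \Per_s(H)\sum_{i=1}^N|E_i|,
\]
with equality only for the honeycomb. The number $s_0$ depends neither on $N$ nor on the lattice. It is not explicit, and we do not treat smaller values of $s$.

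We start from the idea by which Cesaroni and Novaga \cite{cn} classified planar minimal cones for $s$ close to $1$: $\Gamma$-convergence and density estimates that are uniform in $s$ force nonlocal minimizers to look like classical ones. We apply it at all points and all small scales, and find that minimizers of a penalized problem are bounded by networks with triple junctions. Such a limiting argument only gives the honeycomb inequality up to an error, and to remove the error we work on one cell at a time. A cell which is far from $H$ has a definite excess in the hexagonal inequality of Hales, and this excess survives for $s$ close to $1$. For a cell near $H$ we prove an exact nonlocal inequality, in which the interactions at the corners are controlled by a Hardy-type estimate. A stopping argument at the junctions lets us apply it without any regularity theory up to the singular set. Related quantitative uses of Hales' inequality for the classical perimeter are in \cite{carm,cdm}, and expansions around the ball which are uniform as $s\to1$ are in \cite{ffmmm}.

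Finally, we drop periodicity. Theorem \ref{plane} states that
\[
\liminf_{R\to\infty}\frac{\mathcal P_s(\E;B_R)}{|B_R|}\ \ge\ \Per_s(H)
\]
for every partition into cells of area at most $1$. Theorem \ref{clusters} gives a two-term expansion for the energy of the isoperimetric clusters of \cite{cm} with many cells of unit area.

\section{The penalized problem}

In this section we replace the area constraint by a penalization on a large flat torus, and we describe the minimizers for $s$ close to $1$.

Throughout the paper $s\in[1/2,1)$, and $c,C$ are positive numerical constants, independent of $s$, of the torus and of the partition. The words ``for $s$ close to $1$'' refer to a threshold depending only on the parameters already fixed, and never on the torus or on the partition. We set
\[
K(h):=\frac{1-s}{2}\,|h|^{-2-s},\qquad J(A,B):=\int_A\int_BK(x-y)\,dx\,dy,\qquad P(A):=J(A,A^c).
\]
Thus $P=\frac{1-s}2\Per_s$, and $\lambda_s:=P(H)$ tends to $\lambda:=\Per(H)=2\sqrt[4]{12}=3.722\ldots$ as $s\to1$. We have
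\begin{equation}\label{basic}
\int_{|h|>t}K\le C(1-s)t^{-s},\qquad P(A)\ge c|A|^{1-s/2},\qquad P(A)\le Cr^{2-s}\ \text{ if $A\subset B_r$ is convex}.
\end{equation}
The second bound, for sets of finite measure, follows from the minimality of balls \cite{fs}, and the third from $P(A)=\int K(h)|A\setminus(A+h)|\,dh$. Both $P(A\cup B)$ and $P(A\setminus B)$ are at most $P(A)+P(B)$. We recall the following facts from \cite[Theorems 1 and 2]{adpm} and \cite{dav}.

\begin{theorem}\label{gamma}
Let $B$ be a disc and $s=s_n\to1$. If $J(A_n\cap B,B\setminus A_n)$ is bounded, then $(A_n)$ is precompact in $L^1(B)$, and every limit $A$ of the sequence satisfies $\Per(A;B)\le\liminf_nJ(A_n\cap B,B\setminus A_n)$. If $\Per(A;B)<\infty$, then $J(A\cap B,B\setminus A)$ tends to $\Per(A;B)$ and is at most $C_B\Per(A;B)$.
\end{theorem}

Let $G$ be a lattice whose nonzero vectors have length at least $R_0$, where $R_0\ge100$ is a numerical constant to be fixed in Proposition \ref{structure}. Let $T=\R^2/G$, with projection $\pi$ and distance $d$. We identify discs of radius at most $R_0/4$ in $T$ with Euclidean discs. We define $J_T$ as $J$, with $d(x,y)$ in place of $|x-y|$, and we put
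\[
P_T(A):=J_T(A,T\setminus A)+\theta|A|,
\]
where $\theta$ is the integral of $K$ outside the Voronoi cell of $G$. If $E\subset\R^2$ and $\pi$ is injective on $E$, then
\begin{equation}\label{proj}
P(E)=P_T(\pi E)+\iint_{E\times E}\big[K(d(\pi x,\pi y))-K(x-y)\big]dx\,dy\ \ge\ P_T(\pi E).
\end{equation}
Indeed, for the kernel $K_n=\min(K,n)$ both perimeters equal $|E|\,\|K_n\|_{L^1}$ minus the self-interaction of the set, and \eqref{proj} follows by monotone convergence. In particular $P_T=P$ on subsets of a disc of radius $R_0/4$.

We minimize, among all partitions of $T$, the functional
\[
\F(\E):=\sum_i\Big(P_T(E_i)+20\,(|E_i|-1)_+\Big).
\]
We describe a partition also by its label function $u$, equal to $i$ on $E_i$, and we write $I(u):=\sum_iJ_T(E_i,T\setminus E_i)$. From now on a \emph{minimizer} is a partition with finitely many cells which minimizes $\F$.

\begin{lemma}\label{exist}
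Minimizers exist. For $s$ close to $1$ they satisfy $|E_i|\le7/5$ for all $i$, and
\begin{align}
&I(u)\le I(v)+20\,|\{u\ne v\}|&&\text{for every partition }v,\label{almost}\\
&\textstyle\sum_iP(E_i\cap B_r(x))\le C(r^{2-s}+r^2)&&\text{for }x\in T,\ r\le R_0/4.\label{upper}
\end{align}
\end{lemma}

\begin{proof}
Merging cells of total area at most $1$ does not increase $\F$. So we may restrict to partitions with at most $2|T|+1$ cells, and the direct method applies. Changing the labels on a set $Z$ raises the penalization by at most $20|Z|$, which gives \eqref{almost}. If $v$ is obtained by giving a new label to $B=B_r(x)$, we get $\sum_iJ(E_i\cap B,B\setminus E_i)\le2P(B)+20|B|$, and \eqref{upper} follows.

Let $E$ be a cell of area $m>1$, and let $B(z)$ be the disc of unit area centred at $z$. By Fubini's theorem,
\[
\int_T|E\cap B(z)|\,dz=m,\qquad\int_TJ_T\big(E\cap B(z),E\setminus B(z)\big)dz\le m\,P(B(0))\le4m,
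\]
since $P(B(0))\to2\sqrt\pi$. Hence for some $z$ we have $a:=|E\cap B(z)|>0$, and making $E\cap B(z)$ a new cell raises $I$ by at most $8a$. The penalization drops by $20\min(a,m-1)$. Therefore $m-1\le2a/5\le2/5$.
\end{proof}

Next comes the infiltration lemma of \cite[Lemma 3.4]{cm}. We include the proof, because the constant must not depend on $s$ or on the number of cells.

\begin{lemma}\label{infil}
There is $c_0>0$ with the following property. Let $u$ be a minimizer, let $S$ be a set of at most three labels, and let $r\le1$. If $|\{u\notin S\}\cap B_r(x)|\le c_0r^2$, then $u\in S$ a.e.\ in $B_{r/2}(x)$.
\end{lemma}

\begin{proof}
For $t\le r$ let $A_t=\{u\notin S\}\cap B_t(x)$ and $m(t)=|A_t|$. Giving $A_t$ the label $j\in S$, we obtain from \eqref{almost} that $J_T(A_t,E_j)\le J_T(A_t,T\setminus B_t(x))+10m(t)$. Summing over $j$ and using \eqref{basic},
\[
c\,m(t)^{1-s/2}\le P(A_t)\le C(1-s)\int_{A_t}(t-|y-x|)^{-s}dy+Cm(t).
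\]
For small $c_0$ the last term is absorbed on the left, and integration in $t$ gives $\int_0^tm^{1-s/2}\le Ct^{1-s}m(t)$. Since $1-s/2\le3/4$, the numbers $m_k=r^{-2}m\big((1+2^{-k})r/2\big)$ satisfy $m_{k+1}\le(C2^km_k)^{4/3}$. They tend to $0$ if $c_0$ is small.
\end{proof}

We denote by $\bar E_i$ the support of $\chi_{E_i}dx$, and we set $\Sigma_{ij}=\bar E_i\cap\bar E_j$ for $i\ne j$ and $\Sigma=\bigcup\Sigma_{ij}$. Points which lie in three or more supports are called \emph{triple points}, and they form the set $V$.

\begin{definition}
A \emph{model} is a labelled partition $(M_i)$ of $\R^2$ which consists of the whole plane, of two half-planes, or of three sectors of opening $2\pi/3$ with a common vertex. In the last case it is called a \emph{triod}. We say that $\E$ is \emph{$\eps$-close} to the model in $B_r(x)$ if $\dist(y,M_i)\le\eps r$ for every $i$ and every $y\in\bar E_i\cap B_r(x)$.
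\end{definition}

If this holds with $\eps$ small, the points of $M_i\cap B_r(x)$ farther than $\eps r$ from $\partial M_i$ belong to $\bar E_i\setminus\Sigma$. Consequently $\Sigma\cap B_r(x)$ lies within $\eps r$ of the interface of the model, and the points of this interface in $B_{3r/4}(x)$ lie within $3\eps r$ of $\Sigma$.

\begin{theorem}\label{flat}
For every small $\eps>0$ there is $r_\eps\in(0,1)$ such that, for $s$ close to $1$, every minimizer satisfies the following for all $r\le r_\eps$ and $x\in T$.
\begin{itemize}
\item[i)] $\E$ is $\eps$-close to a model in $B_r(x)$.
\item[ii)] If $x\in V$, the model can be taken to be a triod with vertex $x$.
\item[iii)] If $x\in\Sigma$ and $\dist(x,V)\ge2r$, it can be taken to be a pair of half-planes with $x$ on their boundary.
\end{itemize}
\end{theorem}

\begin{proof}
Suppose that i) fails along a sequence of tori and of minimizers, with $s_n\to1$ and $r_n\to0$. We rescale $B_{r_n}(x_n)$ to $B_1$. The rescaled partitions $u_n=(E_i^n)$ satisfy \eqref{almost} with $20r_n^{s_n}$ in place of $20$, and $\sum_iP(E_i^n\cap B_R)\le CR^{2-s_n}$ for $R\le1/r_n$.

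We order the labels so that the integral of $e^{-|y|}$ over $E_i^n\cap B_{1/r_n}$ is nonincreasing in $i$. Then $|E_i^n\cap B_R|\le C_R/i$, and by \eqref{basic} we have $\sum_{i>k}|E_i^n\cap B_R|\le C_Rk^{-1/4}$. By Theorem \ref{gamma}, a subsequence converges locally in measure to a partition $u=(M_i)$ of $\R^2$ with $\sum_i\Per(M_i;B_R)\le CR$.

We claim that $u$ locally minimizes the classical perimeter. Let $v=(M_i')$ have locally finite total perimeter and agree with $u$ outside $B_R$. For $t\in(R+1,R+2)$ we compare $u_n$ with the partition equal to $v$ in $B_t$ and to $u_n$ outside, and we find
\[
\sum_iJ(E_i^n\cap B_t,B_t\setminus E_i^n)\le\sum_iJ(M_i'\cap B_t,B_t\setminus M_i')+C(1-s_n)\int_{B_t\cap\{v\ne u_n\}}\frac{dy}{(t-|y|)^{s_n}}+o(1).
\]
The integral in $t$ of the second term on the right is at most $C(1-s_n)|B_R|+C|\{u\ne u_n\}\cap B_{R+2}|$, which tends to $0$. So this term tends to $0$ for a.e.\ $t$ along a subsequence, and the claim follows from Theorem \ref{gamma}.

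The limit has finitely many cells (compare \cite{mt}). Indeed, by slicing, for every $R$ there is $t\in(R,2R)$ such that at most $C$ cells have nonzero trace on $\partial B_t$. No other cell has positive measure in $B_t$, since merging that part with an adjacent cell would lower the perimeter. Now a planar local minimizer with finitely many cells is a locally finite network of straight edges meeting in threes at $120$ degrees, and the minimal cones are models; see \cite[Section 30.3]{maggi} and \cite[Theorem 4.2]{npt}. The interface of $u$ thus has density at most $3/2$ at infinity. By the monotonicity formula, $u$ is a triod if it has a junction. Otherwise its interface is a union of disjoint lines, and there is at most one. So $u$ is a model.

Given $y\in B_1$, let $S$ be the set of labels of $u$ in $B_{\eps/2}(y)$. For large $n$, independent of $y$, Lemma \ref{infil} gives $u_n\in S$ a.e.\ in $B_{\eps/4}(y)$. Hence $u_n$ is $\eps$-close to $u$ in $B_1$, and this contradiction proves i).

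For the other statements we use i) with $\eps'=\eps/100$. If $x\in V$, the model has three cells within $\eps'r$ of $x$. It is then a triod with vertex within $2\eps'r$ of $x$, and ii) follows by a translation.

Conversely, let $\E$ be $\eps'$-close in $B_r(x)$ to a triod with vertex $q\in B_{r/2}(x)$. Then three cells come within $2\eps'r$ of $q$, so the model in $B_{r/2}(q)$ is a triod with the same labels and with vertex within $3\eps'r$ of $q$. Iterating, the vertices converge to a triple point within $6\eps'r$ of $q$. Under the assumptions of iii), the model in $B_{4r}(x)$ therefore has no vertex in $B_{3r/2}(x)$, and its interface passes within $4\eps'r$ of $x$. It coincides with a pair of half-planes in $B_{5r/4}(x)$, and we conclude by a translation.
\end{proof}

By i) the closed set $\Sigma$ has no density points, so $|\Sigma|=0$. We replace $E_i$ by the open set $\bar E_i\setminus\Sigma$, and we call \emph{faces} the connected components of the cells.

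We recall Reifenberg's theorem \cite{reif}, in the form of \cite[Theorem 1.1]{dt}. There is $\eps_0>0$ with the following property. Let $S\subset\R^2$ be closed and $x\in S$. Suppose that for all $y\in S\cap B_{10r}(x)$ and $t\le10r$ the set $S$ is, in $B_t(y)$, within two-sided distance $\eps_0t$ of a line through $y$. Then $S\cap B_r(x)=g(L)\cap B_r(x)$, where $L$ is a line through $x$ and $g$ is a homeomorphism of the plane with $|g-\mathrm{id}|\le r/20$.

\begin{proposition}\label{structure}
For $R_0$ large and $s$ close to $1$, every minimizer has the following properties.
\begin{itemize}
\item[i)] Triple points are at mutual distance at least $c$. Each $\Sigma_{ij}$ is a finite disjoint union of Jordan curves not meeting $V$, and of Jordan arcs meeting $V$ exactly at their two endpoints. Points $x,y\in\Sigma_{ij}$ with $d(x,y)\le c$ are joined in $\Sigma_{ij}$ by an arc of diameter at most $Cd(x,y)$.
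\item[ii)] Distinct faces of the same cell are at distance at least $c$. Every face $F$ satisfies $|F|\ge c$, $\diam\,F\le C$ and $P(F)\le C$.
\end{itemize}
\end{proposition}

\begin{proof}
We apply Theorem \ref{flat} with a small numerical $\eps$, and we put $r_*=r_\eps$. If $p\in V$ and $r\le r_*$, all triple points in $B_r(p)$ lie within $2\eps r$ of $p$. So triple points are at mutual distance at least $r_*/2$. By Theorem \ref{flat} iii) and Reifenberg's theorem, $\Sigma\setminus V$ is a one-dimensional manifold, and
\begin{equation}\label{arc}
\begin{gathered}
\text{if $x\in\Sigma_{ij}$, $r\le r_*/20$ and $\dist(x,V)\ge50r$,}\\
\text{then $\Sigma\cap B_{r/2}(x)$ lies in one arc of $\Sigma_{ij}\cap B_r(x)$.}
\end{gathered}
\end{equation}
Let $p\in V\cap\Sigma_{ij}$ and $r\le r_*/4$. In the annulus $\{r/4\le|x-p|\le r\}$, the set $\Sigma_{ij}$ is within two-sided distance $C\eps r$ of a ray from $p$. We apply \eqref{arc} to a chain of discs of radius $r/400$ along the ray, and then repeat with $r/2,r/4,\dots$ in place of $r$. It follows that any two points of $\Sigma_{ij}\cap B_r(p)\setminus\{p\}$ are joined in $\Sigma_{ij}\cap B_{2r}(p)\setminus\{p\}$. Hence exactly one end of the manifold $\Sigma_{ij}\setminus V$ converges to $p$, and $\Sigma_{ij}$ is a compact one-dimensional manifold with boundary $V\cap\Sigma_{ij}$. The last claim in i) follows from \eqref{arc} if $\dist(x,V)\ge200\,d(x,y)$, and from the statement about $B_r(p)$ otherwise.

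Let $y\in E_i$ and $t=\dist(y,\Sigma)\le r_*/10$, and consider the model in $B_{10t}(y)$. Moving $y$ by $2t$ in the direction of the axis of the convex cone $M_i$, we stay in $E_i$ and reach a point at distance at least $2t$ from $\Sigma$. We iterate this step and put $t_*=r_*/20$. Then every point of a face $F$ is within $4t_*$ of the centre of a disc of radius $t_*$ contained in $F$. This gives $|F|\ge c$. Since $|F|\le7/5$, a maximal disjoint family of such discs has at most $C$ elements, and the concentric discs of radius $6t_*$ cover $F$. As $F$ is connected, $\diam\,F\le C$. This bound does not depend on $R_0$, and we fix $R_0$ to be $100$ times larger.

If $y,y'\in E_i$ and $d(y,y')\le t_*$, the two centres just found lie in the cell $M_i$ of the model in $B_{r_*}(y)$, at distance at least $t_*/2$ from its boundary. The segment joining them lies in $E_i$, so $y$ and $y'$ belong to the same face. Finally, if $F\subset E_i$ and $B$ is a disc of radius $C$ containing $F$, then $P(F)\le P(E_i\cap B)+J_T(F,E_i\setminus F)\le C$ by \eqref{upper} and \eqref{basic}.
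\end{proof}

We can now regard a face $F$, together with its neighbours, as a subset of the plane. Each of the three cells at a triple point has exactly one face there, bounded by two of the three arcs. So $\partial F$ is a disjoint union of Jordan curves, an outer one and $h_F$ inner ones. A curve which contains a triple point contains at least two, since consecutive arcs border different cells.

On each curve without triple points we mark two points realizing its diameter. Triple points and marked points are called \emph{nodes}, and the arcs between consecutive nodes are called \emph{edges}. The edges of $F$ are oriented with $F$ on their left. Every curve encloses a face, so it has diameter at least $c$, and $h_F\le C$. Hence the number $N_F$ of nodes on $\partial F$ is at most $C$.

Let $n$ be the number of curves without triple points. Each of them is an inner curve of some face, so $n\le\sum_Fh_F$. Euler's formula on $T$ reads $\sum_F(1-h_F)=\#V/2$, while $\sum_FN_F=3\,\#V+4n$. Therefore
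\begin{equation}\label{euler}
\sum_F(N_F-6)\le0.
\end{equation}

We have not shown that the edges are rectifiable, and we shall work with inscribed polygons instead. For a path $\gamma$, let $w_\gamma$ be the winding number of $\gamma$ followed by its reversed chord. If $\gamma$ is rectifiable, its signed area is $a(\gamma):=\int w_\gamma$. Since $|Dw_\gamma|(\R^2)\le2\,\len(\gamma)$, the Sobolev inequality gives
\begin{equation}\label{wind}
\int_Z|w_\gamma|\le C\,\len(\gamma)\,|Z|^{1/2}\qquad\text{for every measurable }Z.
\end{equation}

\begin{proposition}\label{poly}
Let $\eta\in(0,1)$. For $s$ close to $1$, with every edge $e$ of a minimizer we can associate a polygonal path $\gamma_e$ with the same endpoints, which is reversed when $e$ is reversed, in such a way that:
\begin{itemize}
\item[i)] $e$ lies within $\eta$ of $\gamma_e$, and $w_e=w_{\gamma_e}$ outside a set of area at most $\eta$;
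\item[ii)] $\len(\gamma_e)\le J(F,F')+\eta$ if $e$ separates the faces $F$ and $F'$;
\item[iii)] $\sum_{e\subset\partial F}\len(\gamma_e)\le P(F)+\eta$ for every face $F$.
\end{itemize}
\end{proposition}

\begin{proof}
Let $\eps$ be small and $\rho=\eps r_\eps$. Let $e$ go from $z_0$ to $q$. If $|z_k-q|\le2\rho$, we set $z_{k+1}=q$ and stop. Otherwise $z_{k+1}$ is the last point of $e$ at distance $2\rho$ from $z_k$. Apart from the final one, the discs $B_\rho(z_k)$ are disjoint, so the process ends. Let $\gamma_e$ be the path through the points $z_k$.

By Proposition \ref{structure} i), the part of $e$ between $z_k$ and $z_{k+1}$ has diameter at most $C\rho$. So $w_e=w_{\gamma_e}$ outside the $C\rho$-neighbourhood of $e$. Covering $e$ with $Cr_\eps^{-2}$ discs of radius $r_\eps/2$ and using Theorem \ref{flat} i), we see that this neighbourhood has area at most $C\eps$. This proves i).

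We discard the points $z_k$ within $200\rho$ of a node, which are at most $C$. By \eqref{arc}, the discs $B=B_\rho(z_k)$ that remain are disjoint also when they come from different edges. By Theorem \ref{flat} iii), in each of them $F$ and $F'$ are the only faces, and they are $\eps$-close to two half-discs. Given $\eta'>0$, the lower bound in Theorem \ref{gamma} and scaling give
\[
J(F\cap B,F'\cap B)\ge(1-\eta')\,2\rho,
\]
provided that we first take $\eps$ small and then $s$ close to $1$. The sum of these terms along $e$ is thus at least $(1-\eta')(\len(\gamma_e)-C\rho)$. Since $J(F,F')\le P(F)\le C$ and $N_F\le C$, we obtain ii) and iii).
\end{proof}

\section{Hexagonal inequalities}

This section contains two inequalities for a single cell. The first is classical and serves for cells far from $H$. The second is nonlocal and serves for cells near $H$.

Let $\gamma$ be a closed curve of length $L$ and signed area $a$, divided by $N\ge2$ nodes into paths $\gamma_1,\dots,\gamma_N$ with signed areas $a_j$. We put $\tau(t)=\max(-\frac12,\min(t,\frac12))$ and
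\[
\Delta(\gamma):=L+\frac\lambda2\sum_j\tau(a_j)+0.0505\,(N-6)-\lambda\min(1,a).
\]

\begin{theorem}[{\cite[Theorem 4]{hales}}]\label{hales}
If $\gamma$ is piecewise simple and $a\ge\min\big(1,2\pi/(\sqrt3N^2)\big)$, then $\Delta(\gamma)\ge0$, with equality only if $\gamma$ is a regular hexagon of unit area.
\end{theorem}

The isoperimetric inequality for signed areas states that $L^2\ge4\pi|a|$. As in \cite[Sections 5 and 6]{hales}, it implies that $\gamma_j$ is at least as long as the circular arc with the same endpoints and the same signed area. In particular
\begin{equation}\label{dido}
\len(\gamma_j)\ge\sqrt{2\pi|a_j|}\ge2\sqrt\pi\,|\tau(a_j)|\ge\frac\lambda2|\tau(a_j)|.
\end{equation}

\begin{definition}
A closed curve with nodes is \emph{$\delta$-hexagonal} if $N=6$ and there is a regular hexagon of unit area, with vertices $q_1,\dots,q_6$ in counterclockwise order, such that the $j$-th node is within $\delta$ of $q_j$ and the $j$-th path lies within $\delta$ of $[q_j,q_{j+1}]$.
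\end{definition}

\begin{lemma}\label{gap}
Let $M,\delta>0$. There is $\kappa>0$ such that every polygonal curve with $N\le M$, $L\le M$ and $\sqrt a\ge1/(4N)$ satisfies $\Delta(\gamma)\ge0$, and also $\Delta(\gamma)\ge\kappa$ unless it is $\delta$-hexagonal.
\end{lemma}

\begin{proof}
Replacing each path by a circular arc as above does not change $a$ or $a_j$, and does not increase $\Delta$. We first show that $\Delta>0$ for curves made of circular arcs in the range $1/(4N)\le\sqrt a\le1.91/N$, which contains the values not covered by Theorem \ref{hales}.

Let $t=\sum_{a_j<0}|\tau(a_j)|$ and $y=L/(2\sqrt\pi)$. By \eqref{dido} we have $t\le y$. Reflecting the arcs with $a_j<0$ across their chords, we also get $y^2\ge a+2t$. For $y\ge2$ the first bound gives $L-\frac\lambda2t\ge3.3$. For $\sqrt a\le y\le2$ the second gives $L-\frac\lambda2t\ge2\sqrt\pi\,y-\frac\lambda4(y^2-a)$, and this concave function of $y$ is at least $3.3\sqrt a$ at both endpoints. As $a\le1$, in both cases
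\[
\Delta\ge3.3\sqrt a-\lambda a+\frac\lambda2\sum_{a_j>0}\tau(a_j)-0.0505\,(6-N).
\]
The function $3.3\sqrt a-\lambda a$ is concave in $\sqrt a$. Checking the endpoints of the range, it is larger than $0.24$, $0.19$, $0.15$ for $N=3,4,5$ respectively, and it is positive for $N\ge6$. If $N=2$, then $a=a_1+a_2$ and the sum is at least $\min(a,\frac12)$, so the first three terms together exceed $0.38$. Hence $\Delta>0$ in this range, and by Theorem \ref{hales} we have $\Delta\ge0$ whenever $\sqrt a\ge1/(4N)$.

Let now $\Delta(\gamma^n)\to0$. Up to translations and a subsequence, $N$ is constant, and the nodes and the numbers $a_j$ converge. The curve made of circular arcs with the limit data has $\Delta=0$, so it is a regular hexagon of unit area. Its arcs are then segments, $a_j=0$ and $N=6$, and its nodes are the vertices. Moreover the length of each $\gamma_j^n$ tends to that of the corresponding side. So $\gamma^n$ is $\delta$-hexagonal for large $n$.
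\end{proof}

We turn to the nonlocal inequality, beginning with polygons. We identify a hexagon $Q$ with the list $z\in\mathbb C^6$ of its vertices in counterclockwise order. The regular hexagons form the linear space $\mathcal R=\{(\alpha+\beta\omega^j)_j:\alpha,\beta\in\mathbb C\}$, where $\omega=e^{i\pi/3}$, and we put $\dev(Q)=\dist(z,\mathcal R)$.

\begin{lemma}\label{hexagons}
If $s$ is close to $1$ and the vertices of $Q$ are close enough to those of a regular hexagon of unit area, then $P(Q)\ge\lambda_s|Q|^{1-s/2}+c\,\dev(Q)^2$.
\end{lemma}

\begin{proof}
Let $\Phi_s(z)=P(Q)-\lambda_s|Q|^{1-s/2}$ and $\Phi_1(z)=\Per(Q)-\lambda|Q|^{1/2}$. The Laplacian of $|x|^{-s}$ is $s^2|x|^{-2-s}$. So the divergence theorem gives, with $e_j=z_{j+1}-z_j$,
\[
P(Q)=\sum_j\frac{|e_j|^{2-s}}{s^2(2-s)}+\frac{1-s}{2s^2}\sum_{j\ne k}e_j\cdot e_k\int_0^1\!\!\int_0^1\frac{dt\,dt'}{|z_j+te_j-z_k-t'e_k|^{s}}.
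\]
For $k=j+1$ the integrand and its derivatives in $z$ up to order three are bounded by $C/(1-t+t')$, which is integrable. For nonadjacent sides they are bounded. Hence $\Phi_s\to\Phi_1$ in $C^3$ near $H$.

By scaling, $\Phi_s$ vanishes on $\mathcal R$. It is invariant under the isometry $(z_j)\mapsto(\omega^{-1}z_{j+1})$, whose fixed points are the regular hexagons centred at $0$. At such a point $\nabla\Phi_s$ is itself a fixed vector, hence tangent to $\mathcal R$, hence zero. By translation, $\nabla\Phi_s=0$ at all regular hexagons.

By \cite[Proposition 2.1]{carm}, which rests on \cite{in}, for a convex hexagon $Q$ of unit area the deficit $\Per(Q)^2-\lambda^2$ controls the square of the Hausdorff distance of $\partial Q$ from the boundary of some regular hexagon. Near $H$ this means that $\Phi_1\ge c\,\dev^2$, so the Hessian of $\Phi_1$ is positive definite on $\mathcal R^\perp$. The same holds uniformly for $\Phi_s$, and we conclude by Taylor's formula at the nearest point of $\mathcal R$.
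\end{proof}

Consider now a side of length $\ell\le2/3$. We choose coordinates in which it is $[0,\ell]\times\{0\}$ and the polygon lies in $\Pi=\{x_2<0\}$. We set
\[
d_\ell(t)=\min(t,\ell-t),\qquad R=\{x:\ |x_2|\le d_\ell(x_1)/4\}.
\]

\begin{definition}
A \emph{perturbation} of the side is a function $\sigma$, vanishing outside the rhombus $R$, such that $\chi_\Pi+\sigma$ is the characteristic function of a set $A$. We put $b(h)=|A\setminus(A+h)|$ and
\[
D(\sigma):=2\int_{h_2>0}K(h)\,b(h)\,dh,\qquad W(\sigma):=\int|\sigma(x)|\,\frac{|x_2|}{d_\ell(x_1)^{1+s}}\,dx.
\]
\end{definition}

The quantity $D(\sigma)$ is the energy of $A$ relative to that of $\Pi$, in the form given by the calibrations of \cite{cabre,pag}. Note that $|\int\sigma|\le|R|/2\le1/36$.

\begin{lemma}\label{hardy}
For $s$ close to $1$, every perturbation satisfies $D(\sigma)\ge c\,W(\sigma)$ and $D(\sigma)\ge4\big(\int\sigma\big)^2$.
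\end{lemma}

\begin{proof}
Let $M(t)=\int_0^\infty y\,\chi_A(t,y)\,dy$, which vanishes for $t\le0$. Fix $h>0$ and $\alpha\in(0,1/8)$. For $t>0$ put $\beta=1-\alpha h/(t+h)$, and let $Z_\alpha(t)$ be the set of $y>0$ such that $(t,y)\in A$ and $(t-h,\beta y)\notin A$. The substitution $y\mapsto\beta y$ gives $\beta^2M(t)\le M(t-h)+\int_{Z_\alpha(t)}y\,dy$, so that
\[
M(t)-M(t-h)\le\frac h4\,\frac{M(t)}{t+h}+\int_{Z_\alpha(t)}y\,dy.
\]
We divide by $t+h$ and integrate over $t>0$. The left side becomes $\int\frac{hM(t)\,dt}{(t+h)(t+2h)}\ge\frac h2\int\frac{M(t)\,dt}{(t+h)^2}$. Hence
\[
\frac h4\int_0^\infty\frac{M(t)}{(t+h)^2}\,dt\le\int_0^\infty\!\!\int_{Z_\alpha(t)}\frac y{t+h}\,dy\,dt.
\]
We now integrate in $\alpha$, using for fixed $(t,y)$ the variable $k=\alpha hy/(t+h)$. Since $y\le t/4$ on $A$, we have $k\le h$, and we obtain
\[
\frac{h^2}{32}\int_0^\infty\frac{M(t)}{(t+h)^2}\,dt\le\int_0^hb(h,k)\,dk.
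\]
As $K(h,k)\ge c(1-s)h^{-2-s}$ for $k\le h$, it follows that
\[
D(\sigma)\ge c\int_0^\infty M(t)\int_0^t\frac{(1-s)h^{-s}}{(t+h)^2}\,dh\,dt\ge c\int_0^\infty\frac{M(t)}{t^{1+s}}\,dt.
\]
The value of $D$ does not change if we reflect $A$ across $\{x_1=\ell/2\}$, or if we replace $A$ by the complement of its reflection across $\{x_2=0\}$. Adding the four resulting inequalities gives the first claim.

For the second, let $f(t)=\int\sigma(t,y)\,dy$ and $a=\int\sigma$. For $0<h\le1/12$ the function $g(t)=f(t)-f(t-h)$ is supported in $[0,w]$, with $w=3/4$. Since $\int(t-w/2)g(t)\,dt=-ha$, we have $\int|g|\ge2h|a|/w$. Comparing the vertical sections of $A$, for $k>0$ we get
\[
b(h,k)+b(-h,k)\ge\int(|g(t)|-k)_+\,dt\ge\big(2h|a|/w-wk\big)_+.
\]
The right side vanishes for $k\ge h/10$, and its integral over $k>0$ is $2h^2a^2/w^3$. Therefore
\[
D(\sigma)\ge(1.01)^{-3/2}\,\frac{2a^2}{w^3}\,(1-s)\int_0^{1/12}h^{-s}dh\ge4.6\cdot12^{s-1}a^2.\qedhere
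\]
\end{proof}

Let $H_\ell\subset\overline\Pi$ be the regular hexagon with side $[0,\ell]\times\{0\}$. We define
\[
\psi_\ell(t):=\int_{\Pi\setminus H_\ell}K((t,0)-y)\,dy,\qquad
\varphi(\sigma):=\int\sigma(x)\Big[\Big(1-\frac s2\Big)\lambda_s-2\psi_\ell(x_1)\Big]dx.
\]
The term $\varphi(\sigma)$ will play the role of $\frac\lambda2\tau(a_j)$. Its weight depends only on $\ell$ and $d_\ell(x_1)$, so it is the same from both sides of the segment. Since $\psi_\ell\le C(1-s)d_\ell^{-s}$, we have
\begin{equation}\label{flux}
\varphi(\sigma)-\frac\lambda2\int\sigma\to0\qquad\text{as $s\to1$, uniformly in $\sigma$ and $\ell$.}
\end{equation}
For a set $F$ of finite measure we write
\[
\D(F):=P(F)+20\,(|F|-1)_+-\lambda_s|F|.
\]

\begin{proposition}\label{near}
There is $\delta_0>0$ such that the following holds for $s$ close to $1$. Let the vertices of $Q$ be within $\delta_0$ of those of a regular hexagon of unit area, let $\sigma_1,\dots,\sigma_6$ be perturbations of the sides of $Q$, and let $\chi_F=\chi_Q+\sum_j\sigma_j$. Then
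\[
\D(F)+\sum_j\varphi(\sigma_j)\ \ge\ \big||F|-1\big|+c\,\dev(Q)^2+c\sum_jW(\sigma_j).
\]
\end{proposition}

\begin{proof}
The side of $H$ has length $0.620\ldots$, so all sides of $Q$ are shorter than $2/3$. Let $\Pi_j\supset Q$ and $R_j$ be the half-plane and the rhombus of the $j$-th side, and let $\psi_j=K*\chi_{\Pi_j\setminus Q}$. We claim that
\begin{equation}\label{expand}
P(F)=P(Q)+\sum_jD(\sigma_j)+2\sum_j\int\sigma_j\psi_j-\sum_{j\ne k}\int\sigma_j\,K*\sigma_k.
\end{equation}
Replace $K$ by $K_n=\min(K,n)$, so that the perimeter of $E$ becomes $\|K_n\|_{L^1}|E|-\int\chi_E\,K_n*\chi_E$. For $h_2>0$ we have $\Pi\subset\Pi+h$, and hence
\[
b(h)=\int\sigma(x)\big[1-\chi_\Pi(x-h)-\chi_\Pi(x+h)-\sigma(x-h)\big]dx.
\]
The right side is even in $h$, so $D(\sigma)$ becomes $\|K_n\|_{L^1}\int\sigma-2\int\sigma\,K_n*\chi_\Pi-\int\sigma\,K_n*\sigma$. Expanding the perimeter of $F$ and writing $\chi_Q=\chi_{\Pi_j}-\chi_{\Pi_j\setminus Q}$, we get \eqref{expand} for $K_n$. We let $n\to\infty$, by monotone convergence in the terms $P$ and $D$, and by dominated convergence in the others, which we now estimate.

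Let $d_j$ be the function $d_\ell$ of the $j$-th side. In the coordinates of that side put $\mu_j(t)=\int|\sigma_j(t,y)|\,dy$. Since $|\sigma_j|\le1$, we have $\mu_j(t)^2\le4\int|\sigma_j(t,y)||y|\,dy$, and so
\begin{equation}\label{mu}
\int\mu_j^2\,d_j^{-1-s}\le4W(\sigma_j),\qquad\int\mu_j\,d_j^{-s}\le CW(\sigma_j)^{1/2}.
\end{equation}
Points of $R_j$ and $R_k$, with $j\neq k$ and abscissae $t$ and $t'$, are at distance at least $c(d_j(t)+d_k(t'))$. Using $2\mu_j\mu_k\le\mu_j^2+\mu_k^2$ and \eqref{mu}, we see that the last sum in \eqref{expand} is at most $C(1-s)\sum_jW(\sigma_j)$ in absolute value.

A point $x\in R_j$ is at distance at least $c\,d_j(x_1)$ from $\Pi_j\setminus Q$. Hence $\psi_j\le C(1-s)d_j^{-s}$ and $|\nabla\psi_j|\le C(1-s)d_j^{-1-s}$ in $R_j$. Let $\ell$ be the length of the side. The vertices of $Q$ and of $H_\ell$ differ by at most $C\dev(Q)$. So the symmetric difference of $Q$ and $H_\ell$ is covered by two sectors of opening $C\dev(Q)$ around the adjacent sides, with apices at the endpoints of our side, and by a set of area $C\dev(Q)$ at distance at least $c$ from it. It follows that $|\psi_j(t,0)-\psi_\ell(t)|\le C(1-s)\dev(Q)\,d_j(t)^{-s}$. By \eqref{mu},
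\[
\Big|\int\sigma_j(x)\big(\psi_j(x)-\psi_\ell(x_1)\big)dx\Big|\le C(1-s)\big(W(\sigma_j)+\dev(Q)^2\big).
\]

Put $m=|F|$, $X=\sum_j\int\sigma_j$ and $\beta=1-s/2$, so that $|Q|=m-X$. By Lemma \ref{hardy} and the Cauchy--Schwarz inequality, $\frac34\sum_jD(\sigma_j)\ge\frac12X^2$ and $\frac14D(\sigma_j)\ge cW(\sigma_j)$. We insert these bounds and Lemma \ref{hexagons} in \eqref{expand}. For $s$ close to $1$ the errors are absorbed, and
\[
P(F)+\sum_j\varphi(\sigma_j)\ge\lambda_s|Q|^\beta+\lambda_s\beta X+\frac12X^2+c\,\dev(Q)^2+c\sum_jW(\sigma_j).
\]
Since $\lambda/8<1/2$, for small $\delta_0$ we have $\lambda_s|Q|^\beta\ge\lambda_s+\lambda_s\beta(|Q|-1)-\frac12(|Q|-1)^2$. Moreover $|X|\le1/6$ and $|m-1|\le1/5$, so that $(|Q|-1)^2\le X^2+|m-1|$. The first three terms on the right are thus at least $\lambda_s+\lambda_s\beta(m-1)-\frac12|m-1|$. The conclusion follows, because $20(m-1)_+-\frac s2\lambda_s(m-1)\ge\frac32|m-1|$ for $s$ close to $1$.
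\end{proof}

\section{Minimal tilings}

We now apply the two inequalities to the faces of a minimizer of $\F$, and add up the results.

\begin{definition}
A face is \emph{$\delta$-good} if it has no inner curves and its boundary is $\delta$-hexagonal. Otherwise it is \emph{$\delta$-bad}.
\end{definition}

The nodes of a good face are triple points. Its edges need not lie in the rhombi of Proposition \ref{near}, since they could turn slowly around the nodes. We show that such turning has a cost larger than that of cutting it off.

\begin{lemma}\label{good}
There is $C_1$ such that for every $M>0$ there is $\delta>0$, as small as we wish, with the following property. For $s$ close to $1$ and for every minimizer, there are numbers $\rho_p\ge0$ and $\varphi_e$, attached to the nodes and to the oriented edges of the $\delta$-good faces, such that $\varphi_e$ changes sign when $e$ is reversed and
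\begin{equation}\label{goodineq}
\D(F)+\sum_{e\subset\partial F}\varphi_e\ \ge\ M\sum_{p\in\partial F}\rho_p^{2-s}
\end{equation}
for every $\delta$-good face $F$, with equality only if $F$ is a regular hexagon of unit area. Moreover, if $e$ has endpoints $p,q$ and $\gamma_e$ is given by Proposition \ref{poly}, then
\begin{equation}\label{mismatch}
\Big|\varphi_e-\frac\lambda2\tau(a(\gamma_e))\Big|\le C_1\big(\rho_p^{2-s}+\rho_q^{2-s}+\sqrt\eta\big)+o(1),
\end{equation}
where $o(1)$ depends only on $s$ and tends to $0$ as $s\to1$.
\end{lemma}

\begin{proof}
We choose a large integer $n$ depending on $M$, and then $\eps$ small depending on $n$. We take $r_0\le r_\eps$, smaller than $1/10$ and than half the separation constants in Proposition \ref{structure}, and $\delta\le\min(\delta_0,\eps r_0)$.

Let $p$ be a node of a good face and $r_k=2^{-k}r_0$. By Theorem \ref{flat} ii), $\E$ is $\eps$-close in $B_{r_k}(p)$ to a triod $Y_k$ with vertex $p$. As labelled partitions, $Y_k$ is the rotation of $Y_0$ by an angle $\alpha_k$, where $\alpha_0=0$ and $|\alpha_{k+1}-\alpha_k|\le C\eps$. Let $k_p$ be the first index with $|\alpha_k|\ge1/10$, and put $\rho_p=r_{k_p}$. If there is no such index, put $\rho_p=0$. The closed disc of centre $p$ and radius $\rho_p$ is called the \emph{core} of $p$. It does not depend on the face.

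Let $F$ be good and let $Q$ be the hexagon spanned by its nodes. Let $e\subset\Sigma_{ij}$ be an edge of $F$ with endpoints $p,q$, and let $R_e$ be the rhombus of its chord. The edge lies within $2\delta$ of the chord and crosses $\partial B_{r_0/2}(p)$. So the chord makes an angle at most $C\eps$ with the ray of $Y_0$ between the labels $i$ and $j$. If $x\in e$ and $r_{k+1}\le|x-p|<r_k$ with $k<k_p$, the angle between $x-p$ and the chord is then at most $1/10+C\eps$, and $x\in R_e$. The same holds near $q$, and the points of $e$ outside $B_{r_0}(p)\cup B_{r_0}(q)$ lie in $R_e$ because $\delta\le\eps r_0$. Thus $e$ is contained in the union of $R_e$ and the two cores. This union has connected complement, so $w_e$ vanishes outside it.

We define $\sigma_e=w_e$ outside the two cores and $\sigma_e=0$ inside them. We have $\chi_F-\chi_Q=\sum_ew_e$, and the six rhombi do not overlap. Hence $\sigma_e=\chi_F-\chi_Q$ on $R_e$ minus the cores, and $\sigma_e$ is a perturbation of the chord. We set $\varphi_e=\varphi(\sigma_e)$, which changes sign when $e$ is reversed.

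The set $\tilde F$ with $\chi_{\tilde F}=\chi_Q+\sum_e\sigma_e$ equals $Q$ in the cores and $F$ elsewhere. By \eqref{basic} and subadditivity, $\D(\tilde F)\le\D(F)+C\sum_p\rho_p^{2-s}$. Proposition \ref{near} then gives
\begin{equation}\label{cut}
\D(F)+\sum_e\varphi_e\ge\big||\tilde F|-1\big|+c\,\dev(Q)^2+c\sum_eW(\sigma_e)-C\sum_p\rho_p^{2-s}.
\end{equation}

Suppose that $\rho_p>0$. For $\eps$ small we have $k_p>n$ and $0.09\le|\alpha_{k_p-n}|\le0.1$. Let $r=2^n\rho_p$. Consider the points $x$ with $r/2<|x-p|<r$ such that $x-p$ makes an angle between $0.02$ and $0.06$ with the chord of $e$, on the side towards which the ray has turned. They lie in $R_e$, outside the cores, between the chord and the ray of $Y_{k_p-n}$, and at distance at least $cr$ from both. Each of them belongs to exactly one of $F$ and $Q$. Therefore
\[
W(\sigma_e)\ge c\,r^{2-s}\ge c\,2^n\rho_p^{2-s}.
\]
For large $n$, half of the third term on the right in \eqref{cut} is at least $(M+C)\sum_p\rho_p^{2-s}$, and \eqref{goodineq} follows. If equality holds, then all $W(\sigma_e)$ and $\rho_p$ vanish, so that $F=\tilde F=Q$, and also $\dev(Q)=0$ and $|F|=1$.

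Finally, $\sigma_e=w_{\gamma_e}$ outside a set of area $C(\rho_p^2+\rho_q^2+\eta)$, and $\len(\gamma_e)\le C$. By \eqref{wind},
\[
\Big|a(\gamma_e)-\int\sigma_e\Big|\le C(\rho_p+\rho_q+\sqrt\eta).
\]
The function $\tau$ is $1$-Lipschitz and fixes the value $\int\sigma_e$. Thus \eqref{mismatch} follows from \eqref{flux} and from the inequality $\rho\le\rho^{2-s}+(1-s)$, valid for $\rho\in[0,1]$.
\end{proof}

\begin{lemma}\label{bad}
For every $\delta>0$ there is $\kappa>0$ such that, for all small $\eta$ and for $s$ close to $1$, every $\delta$-bad face of a minimizer satisfies
\[
\D(F)+\frac\lambda2\sum_{e\subset\partial F}\tau(a(\gamma_e))+0.0505\,(N_F-6)\ \ge\ \kappa.
\]
\end{lemma}

\begin{proof}
Here $o(1)$ denotes an error which is uniformly small when $\eta$ is small and then $s$ is close to $1$. Let $\gamma$ be the closed curve formed by the paths $\gamma_e$ along the outer curve of $F$. Its length $L$ and its number of nodes $N$ are at most $C$. By Proposition \ref{poly} i) and \eqref{wind}, its signed area satisfies $a\ge|F|-o(1)\ge c$.

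To check that $a$ is not too small we use the device of \cite[Remark 2.7]{hales}. Let $\gamma_e$ be the longest path of $\gamma$, and let $F'$ be the face across $e$. We give $F$ the label of $F'$. The other faces of the cell containing $F$ are at distance at least $c$, so \eqref{almost} gives $2J(F,F')\le20|F|+C(1-s)$. By Proposition \ref{poly} ii),
\[
\frac{4\sqrt{\pi a}}N\le\frac{2L}N\le20a+o(1).
\]
Since $\sqrt\pi/5>1/4$, we get $\sqrt a\ge1/(4N)$, and Lemma \ref{gap} applies to $\gamma$.

We have $\D(F)\ge P(F)-\lambda_s\min(1,|F|)$, and we bound $P(F)$ from below by Proposition \ref{poly} iii). Each inner curve has at least two nodes, and by \eqref{dido} its paths give a nonnegative contribution. So the left side in the statement is at least $\Delta(\gamma)+0.1\,h_F-o(1)$. If $h_F\ge1$, we are done. If $h_F=0$ and $\eta<\delta/2$, then $\gamma$ is not $\delta/2$-hexagonal, since $F$ is $\delta$-bad, and we conclude by Lemma \ref{gap}.
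\end{proof}

\begin{proposition}\label{torus}
There is $s_0<1$, independent of $T$, such that $\F(\E)\ge\lambda_s|T|$ for all $s\in(s_0,1)$ and all partitions $\E$ of $T$. If $\E$ has finitely many cells and equality holds, then its cells are regular hexagons of unit area, meeting edge to edge.
\end{proposition}

\begin{proof}
It is enough to consider a minimizer. We take $\delta$ from Lemma \ref{good} with $M=2C_1$, and then $\kappa$ from Lemma \ref{bad}. Let $n_b$ be the number of bad faces.

A good face has area larger than $0.9$, so each cell contains at most one. The interaction of a face with the rest of its cell is at most $C(1-s)$. Splitting the cells into their faces, we therefore get
\[
\F(\E)-\lambda_s|T|\ge\sum_F\D(F)-C(1-s)\,n_b.
\]
We now add the inequalities of Lemmas \ref{good} and \ref{bad} over all faces. The terms $\varphi_e$ cancel on edges between two good faces, and the terms $\tau(a(\gamma_e))$ cancel on edges between two bad faces. Good faces have $N_F=6$, so by \eqref{euler} the sum of $N_F-6$ over the bad faces is nonpositive. There are at most $Cn_b$ edges between a good and a bad face. On these we use \eqref{mismatch}, and we charge the terms $\rho_p^{2-s}$ to the good face, in which every node belongs to two edges. We obtain
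\[
\F(\E)-\lambda_s|T|\ge\sum_{F\text{ good}}\Big[\D(F)+\sum_{e\subset\partial F}\varphi_e-2C_1\sum_{p\in\partial F}\rho_p^{2-s}\Big]+\big(\kappa-C\sqrt\eta-o(1)\big)n_b,
\]
where $o(1)$ depends only on $s$. We fix $\eta$ small, and then $s_0$, so that the last coefficient is at least $\kappa/2$. By \eqref{goodineq} every bracket is nonnegative, and the inequality is proved. If equality holds, there are no bad faces, every face is a regular hexagon of unit area with nodes at its vertices, and every cell is a single face.
\end{proof}

\begin{theorem}\label{main}
There exists $s_0\in(0,1)$ such that the following holds for every $s\in(s_0,1)$. Let $G$ be any lattice in $\R^2$, and let $E_1,\dots,E_N$ be measurable sets with $0<|E_i|\le1$ such that the sets $E_i+g$, for $g\in G$, form a partition of the plane. Then
\[
\sum_{i=1}^N\Per_s(E_i)\ \ge\ \Per_s(H)\sum_{i=1}^N|E_i|.
\]
Equality holds if and only if the partition is the honeycomb, up to an isometry and null sets.
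\end{theorem}

\begin{proof}
Replacing $G$ by $kG$, and each $E_i$ by $k^2$ of its translates, we may assume that the nonzero vectors of $G$ are longer than $R_0$. Up to null sets, the $E_i$ project injectively onto the cells of a partition $\E$ of $T$. By \eqref{proj} and Proposition \ref{torus},
\[
\sum_iP(E_i)\ge\F(\E)\ge\lambda_s|T|.
\]
If equality holds, the sets $\pi E_i$ are regular hexagons of unit area meeting edge to edge. By \eqref{proj}, moreover, $|x-y|=d(\pi x,\pi y)$ for a.e.\ $x,y\in E_i$. So $E_i$ is a single lift of $\pi E_i$, and the partition is the honeycomb. The converse is clear.
\end{proof}

\begin{remark}
For $N=1$, Theorem \ref{main} says that $H$ is the only minimizer of $\Per_s$, up to isometries, among the fundamental domains of all lattices of unit covolume. This proves the conjecture of \cite{cfn} for the fractional perimeter with $s>s_0$.
\end{remark}

\begin{remark}
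We expect Theorem \ref{main} to hold for all $s\in(0,1)$. Our proof treats the bad faces through the classical inequality of Hales, and to reach smaller values of $s$ by this route one would need a nonlocal substitute for Theorem \ref{hales}.
\end{remark}

\section{Nonperiodic partitions and large clusters}

In this section $s\in(s_0,1)$ is fixed, and constants may depend on it. We pass from the torus to the plane by surrounding a cluster with a randomly translated honeycomb. Let $g(h)=|H\cap(H+h)|$, so that $\lambda_s=\int K(1-g)$.

\begin{lemma}\label{finite}
Let $E_i\subset\R^2$ be at most countably many disjoint measurable sets of area at most $1$, whose union $U$ has finite measure. Then
\[
\sum_iP(E_i)+\int_U\int_{U^c}K(x-y)\,g(x-y)\,dx\,dy\ \ge\ \lambda_s|U|.
\]
\end{lemma}

\begin{proof}
Intersecting all the sets with $B_R$ raises the left side by at most $2J(U\cap B_R,U\setminus B_R)$. The integral of this quantity over $R\in(n,n+1)$ is at most $C|U\setminus B_n|$, which tends to $0$. So we may assume that $U$ is bounded.

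Let $T$ be the quotient of the plane by a large multiple of the lattice of the honeycomb, and let $H_j$ be the hexagons of $T$. For $z\in T$ we apply Proposition \ref{torus} to the partition made of the sets $E_i$ and $(H_j+z)\setminus U$. For $z$ uniformly distributed, two points $x,y$ lie in the same hexagon with probability $g(x-y)$, where $x-y$ is the shortest representative. Hence the mean value of $\sum_jP_T((H_j+z)\setminus U)$ is
\[
\theta|T\setminus U|+J_T(T\setminus U,U)+\int_{T\setminus U}\int_{T\setminus U}K(1-g)=\lambda_s|T\setminus U|+\int_U\int_{U^c}Kg.
\]
Adding $\sum_iP(E_i)$ we obtain at least $\lambda_s|T|$, which is the claim.
\end{proof}

\begin{theorem}\label{plane}
Let $s\in(s_0,1)$ and let $\E$ be a partition of the plane into cells of area at most $1$. Then
\[
\mathcal P_s(\E;\Omega)\ge\Per_s(H)\,|\Omega|-2\,\Per_s(\Omega)
\]
for every bounded open set $\Omega$. In particular $\liminf_{R\to\infty}\mathcal P_s(\E;B_R)/|B_R|\ge\Per_s(H)$, with equality for the honeycomb.
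\end{theorem}

\begin{proof}
We apply Lemma \ref{finite} to the sets $E_i\cap\Omega$, using $g\le1$ and
\[
\sum_i\Per_s(E_i\cap\Omega)\le\mathcal P_s(\E;\Omega)+\Per_s(\Omega).
\]
The second claim follows from $\Per_s(B_R)=CR^{2-s}$. For the honeycomb, $B_R$ meets at most $|B_R|+CR$ hexagons, and the other hexagons contribute at most $\Per_s(B_R)$ in total.
\end{proof}

We conclude with the isoperimetric problem of \cite{cm} for equal areas. Counting the exterior as a cell, we set
\[
e_s(N):=\inf\Big\{\sum_{i=1}^N\Per_s(E_i)+\Per_s\Big(\bigcup_{i=1}^NE_i\Big):\ E_i\subset\R^2\text{ disjoint},\ |E_i|=1\Big\}.
\]

\begin{theorem}\label{clusters}
Let $s\in(s_0,1)$ and let $B^*$ be the disc of unit area. Then, as $N\to\infty$,
\[
e_s(N)=\Per_s(H)\,N+\Per_s(B^*)\,N^{1-s/2}+O(N^{1/2}).
\]
\end{theorem}

\begin{proof}
Let $B_R$ be the disc of area $N$, so that $P(B_R)=P(B^*)N^{1-s/2}$. We have $1-g(h)\ge c\min(1,|h|)$, and $g$ has compact support. Hence $K(1-g)\ge K_0:=\min(K,c)$ for a small $c>0$. The kernel $K_0$ is integrable, radial and nonincreasing. By Lemma \ref{finite} and the Riesz rearrangement inequality, every competitor with union $U$ satisfies
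\[
\sum_iP(E_i)+P(U)-\lambda_sN\ge\int_U\int_{U^c}K_0\ge\int_{B_R}\int_{B_R^c}K_0\ge P(B_R)-2R\int|h|\,(K-K_0)\,dh.
\]
The last integral is finite, which gives the lower bound.

For the upper bound we take the $N$ hexagons of the honeycomb nearest to the origin. Their union $U$ satisfies $B_{R-C}\subset U\subset B_{R+C}$, so it is obtained from $B_{R+C}$ by removing $O(R)$ convex sets of bounded diameter. By \eqref{basic} and subadditivity, $P(U)\le P(B_{R+C})+CR\le P(B_R)+CR$.
\end{proof}

\end{document}
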